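\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\mass}{\mathbf M}
\newcommand{\haus}{\mathcal H}
\newcommand{\An}{\mathrm{An}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title{Infinitely many minimal surfaces with a given boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

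\begin{abstract}
We prove that a null-homologous knot in a closed three-manifold with a generic Riemannian metric bounds infinitely many connected, smooth, embedded minimal surfaces. The main tool is a min-max theory with fixed boundary which assumes neither convexity nor orientability and gives regularity at every boundary point.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the following question.
\begin{itemize}
\item[(Q)] Let $\gamma$ be a smooth simple closed curve which bounds a surface in a closed Riemannian three-manifold. Does $\gamma$ bound infinitely many connected embedded minimal surfaces?
\end{itemize}
We show that it does when the metric is generic, cf.\ Theorem \ref{t:main}. There is no condition on the topology or the curvature of the manifold, or on the size or the knot type of $\gamma$.

The model for (Q) is Serre's theorem \cite{Se} that two points of a closed manifold are joined by infinitely many geodesics. For surfaces without boundary the corresponding statement is Yau's conjecture. It was proved by Marques and Neves \cite{MN} in positive Ricci curvature, by Irie, Marques and Neves \cite{IMN} for generic metrics, and by Song \cite{So} in general.

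Min-max methods for Plateau's problem go back to Morse and Tompkins \cite{MT} and Shiffman \cite{Sh}. They were extended to higher genus by Jost and Struwe \cite{JS}. These works produce parametrized surfaces, which may have self-intersections and branch points. A theory for embedded hypersurfaces was built by De Lellis and Ramic \cite{DR}, who found a third solution between two strictly stable ones. Montezuma \cite{Mo} removed some of their hypotheses, and Marques, Montezuma and Neves \cite{MMN} proved the Morse inequalities. In these three papers $\gamma$ lies in the strictly convex boundary of the ambient space. Convexity confines the surfaces to a wedge, where an argument of White gives curvature estimates.

Two difficulties separate these results from (Q). The first is regularity. The surfaces we look for approach $\gamma$ from all sides. They also come from the space of chains modulo $2$, so they need not be orientable. The theorem of Hardt and Simon \cite{HS} concerns oriented minimizers, and P\'erez's classification \cite{Pe} of stable surfaces bounded by a line uses two-sided stability. Curvature estimates are false, as half of Enneper's surface shows \cite{W2}. We prove that limits of stable surfaces are nevertheless regular at the boundary. This takes up most of the paper.

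The second difficulty is connectedness. A min-max procedure might always return the same solution, accompanied by larger and larger closed minimal surfaces. We show that these closed surfaces would then avoid a fixed neighborhood of $\gamma$. Following the idea of \cite{IMN}, we see that this contradicts the Weyl law of Liokumovich, Marques and Neves \cite{LMN}.

\section{Main statements}

\begin{assumption}
$\M$ is a closed connected smooth three-manifold, and $\gamma\subset\M$ is a smooth simple closed curve whose class in $H_1(\M;\ZZ_2)$ vanishes.
\end{assumption}

\begin{definition}
A \emph{solution} for a metric $g$ is a compact connected minimal surface $\Sigma$, smoothly immersed up to the boundary, whose boundary is mapped diffeomorphically onto $\gamma$ and whose interior is mapped injectively. It is \emph{nondegenerate} if no nontrivial Jacobi field vanishes on $\partial\Sigma$.
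\end{definition}

A solution is embedded exactly when its interior does not touch $\gamma$.

\begin{theorem}\label{t:main}
For a $C^\infty$-generic metric on $\M$, in the sense of Baire, $\gamma$ bounds infinitely many connected, smooth, embedded, nondegenerate minimal surfaces.
\end{theorem}

\begin{corol}\label{c:main}
For a generic metric on $\M$, the same conclusion holds for a generic smooth simple closed curve which is null-homologous modulo $2$.
\end{corol}

Let $\cZ$ be the set of chains modulo $2$ of the form $T_\gamma+\partial\Omega$. Here $T_\gamma$ is a fixed surface with boundary $\gamma$, and $\Omega$ has finite perimeter. We give $\cZ$ the flat topology. The map $\Omega\mapsto T_\gamma+\partial\Omega$ is a double cover, with class $\lambda\in H^1(\cZ;\ZZ_2)$.

\begin{definition}
A \emph{$p$-sweepout} is a continuous map $\Phi$ from a finite complex to $\cZ$ with $\Phi^*\lambda^p\ne0$. The \emph{$p$-width} $\omega_p(g,\gamma)$ is the infimum of $\sup\mass(\Phi)$ over all $p$-sweepouts.
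\end{definition}

Adding $T_\gamma$ changes masses by a bounded amount. Hence the Weyl law for cycles \cite{LMN} gives a universal constant $c_0>0$ such that
\begin{equation}\label{e:weyl}
\lim_{p\to\infty}p^{-1/3}\omega_p(g,\gamma)=c_0\Vol(\M,g)^{2/3}.
\end{equation}
The sweepouts in \cite{LMN} have no concentration of mass. This makes no difference, by Proposition \ref{p:tight} with $\gamma=\emptyset$.

Set $\ell=3^{2p+1}$. An \emph{$\ell$-tuple} is a family of $\ell$ concentric geodesic annuli $\An(q,s_i,t_i)$ with $t_{i+1}\le s_i/10$.

\begin{theorem}\label{t:minmax}
For every metric $g$ and every $p\geq1$ there is a varifold of mass $\omega_p(g,\gamma)$ of the form
\[
V=|\Sigma|+\textstyle\sum_jm_j|S_j|.
\]
Here $\Sigma$ is a solution, the $m_j$ are positive integers, and the $S_j$ are finitely many (possibly no) disjoint closed embedded minimal surfaces, tangent to $\gamma$ wherever they meet it. Moreover, $V$ is stable in at least one annulus of every $\ell$-tuple.
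\end{theorem}

The boundary regularity comes from the following theorem, in which nothing is assumed to be orientable.

\begin{theorem}\label{t:reg}
Let $U\subset\M$ be open, let $q\in\gamma\cap U$, and let $V$ be a varifold in $U$ which is stationary for vector fields tangent to $\gamma$. Assume that on each open $U'\subset\subset U\setminus\{q\}$ it is a limit of smooth, properly embedded, stable minimal surfaces with boundary $\gamma\cap U'$. Then near $q$
\[
V=|\Sigma|+m|S|,
\]
where $m\ge0$ is an integer, $\Sigma$ is a smooth embedded minimal surface with boundary $\gamma$, and $S$ is one without boundary. If $m>0$, then $S$ is tangent to $\gamma$ at $q$, and either it contains $\Sigma$, or it is transversal to $\Sigma$ at $q$ and disjoint from $\Sigma\setminus\gamma$.
\end{theorem}

We do not answer (Q) for every metric, and we do not claim that the surfaces in Theorem \ref{t:main} are orientable. The proof of Theorem \ref{t:reg} uses the dimension in an essential way.

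\section{Notation and outline of the paper}

\subsection{Outline of the paper}
Sections \ref{s:tight} and \ref{s:am} produce an almost minimizing varifold. They follow Almgren and Pitts \cite{Pi}, with a version of the freezing device of \cite{DT,DR} for the flat topology. Sections \ref{s:cones}--\ref{s:compact} prove Theorem \ref{t:reg}. We first classify the tangent cones. We then show that a sheet which touches $\gamma$ is not attached to it by small necks, and finally that distinct sheets are never tangent. Theorem \ref{t:minmax} is proved in Section \ref{s:repl}, and Theorem \ref{t:main} in Section \ref{s:final}.

\subsection{Notation}
We write $\mass(T)$, $\|T\|$ and $|T|$ for the mass, the weight measure and the varifold of a chain or surface $T$. Stability always refers to compactly supported vector fields tangent to $\gamma$. In Sections \ref{s:cones}--\ref{s:compact} we use the following notation.
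\begin{center}
\begin{tabular}{l@{\qquad}l}
$X=(x,y,z)$ & a point of $\RR^3$, with coordinate vectors $e_x,e_y,e_z$;\\
$L$ & the $y$-axis;\\
$\mathbf x$, $r$ & the vector $(x,0,z)$ and its length;\\
$N$, $\nabla$ & a local unit normal, and the tangential gradient;\\
$a$, $b$ & the functions $N\cdot e_y$ and $N\cdot\mathbf x$;\\
$B_s(q)$, $B_s$ & balls centered at $q$ and at $0$;\\
$\Theta(W)$ & the density at infinity, $\lim_{R\to\infty}\|W\|(B_R)/\pi R^2$.
\end{tabular}
\end{center}
We pass to subsequences without relabeling.

\section{Existence of stationary varifolds}\label{s:tight}

Two elements of $\cZ$ differ by $\partial D$ for exactly two complementary sets $D$. The smaller of the two volumes is a distance, denoted $\dist$, which induces the flat topology.

\begin{lemma}\label{l:paste}
Let $T_0\in\cZ$, and let $h:\M\to(0,1)$ be a Morse function whose level sets are $\|T_0\|$-negligible. For $T=T_0+\partial D$ with $D$ of small volume, set
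\[
T^t=T+\partial(D\cap\{h<t\}),\qquad 0\le t\le1.
\]
For every $\delta>0$ there is $\eta>0$ such that $\dist(T,T_0)<\eta$ implies $\mass(T^t)\le\mass(T)+\delta$ for all $t$. The same $\eta$ works for all functions sufficiently $C^3$-close to $h$.
\end{lemma}

Such functions $h$ are dense: embed $\M$ in a Euclidean space and add a generic linear function.

\begin{proof}
Choose $\rho$ with $\|T_0\|(\{|h-t|\le3\rho\})<\delta/4$ for all $t$. The chain $T^t$ equals $T_0$ in $\{h<t\}$ and $T$ in $\{h>t\}$. On $\{h=t\}$ it differs from $T$ by the trace of $D$ from below. Apply the divergence theorem in $D\cap\{h<t\}$ to a cutoff of $\nabla h/|\nabla h|$, whose divergence is integrable. This bounds the area of the trace by
\[
(\|T\|+\|T_0\|)(\{t-\rho<h<t\})+o(1)\qquad\text{as }\eta\to0.
\]
Lower semicontinuity on finitely many sublevel sets gives
\[
\|T_0\|(\{h<t-2\rho\})\le\|T\|(\{h<t-\rho\})+o(1),
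\]
uniformly in $t$. Adding these estimates proves the bound. They are stable under small perturbations of $h$.
\end{proof}

A $p$-sweepout can be restricted to the $p$-skeleton, which is a retract of a finite union of grid cubes in $\RR^{2p+1}$. We take such unions as domains. They have arbitrarily fine open covers in which each set meets at most $\ell-1$ others.

\begin{propos}\label{p:tight}
There are $p$-sweepouts $\Phi_j$, with $|\Phi_j|$ continuous in the varifold topology and $\sup\mass(\Phi_j)\to\omega_p(g,\gamma)$, having the following property. Let $\mathcal K$ be the compact set of subsequential limits of varifolds $|\Phi_j(\xi_j)|$ which have mass $\omega_p(g,\gamma)$. Then every element of $\mathcal K$ is stationary for vector fields tangent to $\gamma$.
\end{propos}

\begin{proof}
Fix a $p$-sweepout $\Phi$ and $\delta>0$. Choose a cover $\{O_i\}$ as above and values $T_i$ of $\Phi$ such that $\dist(\Phi,T_i)<\eta_i/\ell$ on $O_i$. Here $h_i$ and the small number $\eta_i$ are given by Lemma \ref{l:paste} for $T_i$. Order the indices so that $\eta_i$ increases. Take continuous functions $\tau_i\geq0$ supported in $O_i$, with $\max_i\tau_i=1$.

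Starting from $\Phi(\xi)$, apply successively the operation of Lemma \ref{l:paste} for $T_i$, with $t=\tau_i(\xi)$. At most $\ell$ steps are nontrivial. By the ordering, the chain used at step $i$ is within $\eta_i$ of $T_i$. So the mass grows by at most $\ell\delta$. The new family is uniformly close to $\Phi$. It therefore induces the same double cover and is a $p$-sweepout.

Since some $\tau_i$ equals $1$, the new chain consists of pieces of the $T_i$ and of the level sets $\{h_i=\tau_i(\xi)\}$. Perturb the $h_i$ so that no $\|T_k\|$ charges their level sets, and so that level sets of different $h_i$ meet in zero area. These pieces then vary continuously as varifolds.

It remains to apply the pull-tight procedure \cite[Proposition 4.1]{CD} with the linear space of vector fields tangent to $\gamma$, as in \cite[Section 4]{DR}. It only requires continuity of the varifolds, and its flows preserve $\cZ$.
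\end{proof}

\section{Almost minimizing property}\label{s:am}

\begin{definition}
An \emph{$(\varepsilon,\delta)$-deformation} of $T\in\cZ$ in an open set $U$ is a continuous path in $\cZ$ starting at $T$ and constant outside a compact subset of $U$, with supremum of the mass less than $\mass(T)+\delta$ and final mass at most $\mass(T)-\varepsilon$. A varifold $V$ is \emph{almost minimizing} in $U$ if there are $\varepsilon_j\downarrow0$, $\delta_j>0$ and $T_j\in\cZ$ with $|T_j|\to V$, such that $T_j$ has no $(\varepsilon_j,\delta_j)$-deformation in $U$.
\end{definition}

Flows give admissible paths. Hence such a $V$ is stationary and stable in $U$ for vector fields tangent to $\gamma$.

\begin{propos}\label{p:am}
Some $V\in\mathcal K$ is almost minimizing in at least one annulus of every $\ell$-tuple. In particular, it is almost minimizing in all sufficiently small annuli centered at any given point.
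\end{propos}

\begin{proof}
Suppose not, and write $\omega=\omega_p(g,\gamma)$. By compactness of $\mathcal K$ there is $\varepsilon>0$ with the following property for large $j$. To each $\xi_0$ in $K=\{\mass(\Phi_j)\ge\omega-\varepsilon\}$ corresponds an $\ell$-tuple, and $\Phi_j(\xi_0)$ has an $(\varepsilon,\delta)$-deformation in each of its annuli for every $\delta>0$.

Fix $\delta=\varepsilon/8\ell$ and one such deformation. Choose $h$ as in Lemma \ref{l:paste}, with $\{h<1/2\}$ containing the support of the deformation and compactly contained in the annulus. For $\xi$ near $\xi_0$, use the lemma to turn $\Phi_j(\xi)$ into $\Phi_j(\xi_0)$ on $\{h<1/2\}$, and then follow the deformation there. This is an $(\varepsilon-\delta,2\delta)$-deformation of $\Phi_j(\xi)$, continuous in $\xi$.

Cover $K$ by sets $O_i$, each meeting at most $\ell-1$ others, and so small that on each of them these deformations are defined for a whole $\ell$-tuple. We choose one annulus for each $O_i$, so that overlapping sets receive disjoint annuli. Among all annuli still available, take one of least outer radius and assign it to its set. Discard the other annuli of that set. The chosen annulus meets at most one available annulus of each neighboring set; discard those too, and repeat. No set runs out of annuli.

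Run the chosen deformations with cutoff functions supported in the $O_i$, so that at each point of $K$ at least one of them is completed. The changes of mass add up. The result is a $p$-sweepout of mass at most $\sup\mass(\Phi_j)-\varepsilon/2$, which is impossible for large $j$.
\end{proof}

\begin{propos}\label{p:interior}
Let $V$ be stationary in an open set $U\subset\M\setminus\gamma$ and almost minimizing in all small annuli around each point of $U$. Then $V$ is a smooth embedded minimal surface in $U$, with integer multiplicities.
\end{propos}

This is Pitts' regularity theorem \cite[Chapter 7]{Pi}, whose proof is local; see \cite[Section 2]{MN} for coefficients in $\ZZ_2$. Our condition implies his, which is stated for finite sequences of chains that are close in mass. Indeed, if $\mass(\partial D)$ and the volume of $D$ are small, the trace estimate in Lemma \ref{l:paste} shows that $T+\partial(D\cap\{h<t\})$ stays close to $T$ in mass.

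\section{Boundary behavior of stable varifolds}\label{s:cones}

\subsection{Limits of stable surfaces}
In Fermi coordinates $\gamma$ is the line $L$, and the metric differs from the Euclidean one by $O(r)$. Let $U\subset\RR^3$ be open, with a smooth metric $g$. We denote by $\cS(U)$ the class of varifolds which, on each $U'\subset\subset U$, are limits of smooth, properly embedded, stable minimal surfaces $\Sigma_j$ with boundary $L\cap U'$. The metrics $g_j$ of the $\Sigma_j$ may vary and converge smoothly to $g$. For $U=\RR^3$ the metric $g$ is Euclidean. These classes are closed under limits and blow-ups.

A \emph{book} is a finite sum of half-planes bounded by $L$, called its \emph{pages} and counted with multiplicity. We use the following facts about $V\in\cS(U)$.
\begin{itemize}
\item[(S1)] An embedded surface is two-sided in any ball missing its boundary. So Schoen's estimate \cite{Sc} bounds the curvature of $\Sigma_j$ locally by $C/r$. Thus $V$ is smooth and embedded off $L$, and the convergence there is smooth, with multiplicity.
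\item[(S2)] We have $\delta V(Y)=-\int_Lf\cdot Y$, where $|f|\le1$ and $f$ is the weak limit of the inner conormals. Moreover, $V$ is stable.
\item[(S3)] If a varifold is stationary for fields tangent to $L$, it gives no mass to $L$ and satisfies the monotonicity formula at points of $L$. Near a point of density $1/2$, an integral varifold of this kind is a smooth surface with boundary $L$. See \cite{Al} and \cite[Section 7]{DR}.
\item[(S4)] Tangent cones at points of $L$ are books with an odd number of pages. The same holds for cones at infinity when $\Theta(V)<\infty$.
\end{itemize}
To see (S4), note that a circle around $L$ meets $\Sigma_j$ an odd number of times. By (S1), the link of the cone consists of disjoint meridians and great circles missing the poles. By parity there is a meridian, and it would cross any such great circle.

\subsection{A barrier}
Let $\mathbf C$ be a book and select some of the dihedral angles between consecutive pages. Fix a small $\delta>0$. Let $G$ be the set of points of $\RR^3\setminus L$ in the selected angles whose angular distance from $\mathbf C$ is at least $\delta$.

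\begin{lemma}\label{l:barrier}
Let $\Sigma_j$ be as above and converge to $\mathbf C$ in $B_3$, with $g_j$ converging to the Euclidean metric. Suppose each $\Sigma_j$ meets $G\cap B_1$. Then there are $q_j\in L$ and $r_j\to0$ such that $(\Sigma_j-q_j)/r_j\to W\in\cS(\RR^3)$, where $\Theta(W)\le\Theta(\mathbf C)$ and $\spt W$ meets $G$. In the selected angles, $\spt W$ lies within distance $1$ of $\mathbf C$.
\end{lemma}

\begin{proof}
Translate along $L$ so that the given point of $\Sigma_j\cap G$ has $y=0$. Let $\eta_j\to0$ be much larger than the distance from $\mathbf C$ of the points of $\Sigma_j\cap\overline B_1$, and than the $C^1$ distance of $g_j$ from the Euclidean metric. Let $\kappa_j>0$ be the maximum of $r-\eta_jy^2$ on $\Sigma_j\cap G\cap\overline B_1$. It is attained at some $y=y_j$, $r=r_j$. Since $r_j=o(\eta_j)$, we have $y_j\to0$.

Consider a page, say $\{z=0,x>0\}$, and an adjacent sector $\{0<z<x\tan\delta\}$ in a selected angle. The function $2r^2-y^2$ has Hessian of trace at least $2$ on every plane. Hence
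\[
z-\kappa_j-\eta_j(y^2+4x-2r^2)
\]
is subharmonic on $\Sigma_j$. It is nonpositive on $\partial B_1$ inside the sector, and on $z=0$. It is also nonpositive on the other face, because $r\le\kappa_j+\eta_jy^2$ on $\Sigma_j\cap G$. By the maximum principle, in the selected angles and in $B_1$,
\begin{equation}\label{e:barrier}
\dist(X,\mathbf C)\le\kappa_j+\eta_jy^2+4\eta_jr\qquad\text{on }\Sigma_j.
\end{equation}
With $q_j=y_je_y$, the right side is at most $r_j+6\eta_j|X-q_j|$. Now rescale. The area bound follows from monotonicity.
\end{proof}

\subsection{A stability inequality}
The next estimate uses vector fields which are conformal along $L$. A similar use of inner variations for harmonic maps appears in Lin and Wang \cite{LW}.

For a field $Y$ tangent to $L$, let $(DY)^T$ and $(DY)^\perp$ be the tangential and normal parts of its derivative along the surface. If $Z$ is also tangent to $L$, stability and stationarity of $W\in\cS(\RR^3)$ give
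\begin{equation}\label{e:second}
\int\Big(2\det(DY)^T+|(DY)^\perp|^2-\dv_WZ\Big)\,d\|W\|\ge0.
\end{equation}

\begin{lemma}\label{l:cacc}
For $W\in\cS(\RR^3)$ and $R>0$,
\[
\int_{B_R}a^2\,d\|W\|\le C\int_{B_{4R}\cap\{r\ge R\}}a^2\,d\|W\|+\frac C{R^2}\int_{B_{4R}}b^2\,d\|W\|.
\]
\end{lemma}

\begin{proof}
Let $R=1$. Take $\varphi(y)$ and $\chi(r)$ supported in $|y|<2$ and $r<2$, with $\varphi'=1$ on $[-1,1]$ and $\chi=1$ for $r\leq 3/2$. Put
\[
Y=\chi(\varphi e_y+\varphi'\mathbf x)=Y_r\partial_r+Y_ye_y,
\]
and let $J$ be the Jacobian of $(Y_r,Y_y)$ in the variables $(r,y)$. The function $2J-\partial_r(2\varphi'^2r\chi)$ is supported in $\{r>1\}$ and has zero integral, so it is a divergence there. Hence there is a compactly supported, rotationally symmetric $Z=Z_r\partial_r+Z_ye_y$ with $\partial_rZ_r+\partial_yZ_y=2J$ and $Z=2\varphi'^2\mathbf x$ for $r\le1$.

The integrand in \eqref{e:second} vanishes when $a=b=0$. By symmetry it is even in $(a,b)$, so it is at most $C(a^2+b^2)$ for $r\ge1$. For $r\le1$ we have $DY=\varphi'I+\varphi''\mathbf x\otimes e_y$, and the integrand equals
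\[
-2\varphi'^2a^2+2\varphi'\varphi''ab+\varphi''^2b^2(1-a^2)\le-\varphi'^2a^2+2\varphi''^2b^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:liouville}
Let $W\in\cS(\RR^3)$ lie within bounded distance of a book $\mathbf C$ which is its cone at infinity. Then either $W=\mathbf C$, or a limit of translates of $W$ along $L$ is the sum of a book and at least one plane disjoint from $L$. That limit also has cone $\mathbf C$ at infinity.
\end{lemma}

\begin{proof}
By (S1), outside a tube $\{r\le r_0\}$ the varifold consists of graphs of bounded functions $u$ over the pages, with $|\nabla u|\le C/r$. So $b$ is bounded, and Lemma \ref{l:cacc} gives $\int a^2<\infty$. Limits of translates going to infinity therefore have $a\equiv0$. They are invariant along $L$, so they are sums of a book and of planes disjoint from $L$.

Suppose all these limits equal $\mathbf C$. Then the boundary values of each $u$ tend to $0$ as $|y|\to\infty$. The functions $u(R\,\cdot)$ converge to a bounded harmonic function on a half-plane with zero boundary values. Thus $u$ and $r|\nabla u|$ tend to $0$ at infinity. The right side in Lemma \ref{l:cacc} now tends to $0$, so $a\equiv0$ on $W$ itself.
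\end{proof}

\subsection{Tangent cones}
\begin{propos}\label{p:cones}
Every book which belongs to $\cS$ near a point of $L$ has the form $H+mP$, where $H$ is a half-plane, $P$ is a plane containing $L$, and $m\ge0$.
\end{propos}

\begin{proof}
We use induction on the number of pages. Let $\mathbf C=\lim\Sigma_j$ have at least three. They do not all coincide, since $|f|\le1$. Select all the dihedral angles.

The surfaces $\Sigma_j$ meet $G\cap B_1$. Otherwise they would split into parts lying near the different pages, and only one part would have boundary. The others would converge to stationary multiples of half-planes, which do not exist. Let $W$ be given by Lemma \ref{l:barrier}.

In the region $r\ge2(\kappa_j+\eta_jy^2)$, the surface $\Sigma_j$ lies in thin sectors around the pages. By (S1), for small $\delta$, it is there a covering of each page, of constant degree. Hence $W$ has cone $\mathbf C$ at infinity, including multiplicities.

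Since $W$ meets $G$, it differs from $\mathbf C$. Lemma \ref{l:liouville} gives an element of $\cS(\RR^3)$ consisting of a book $\mathbf C_0$ and some planes disjoint from $L$. By induction $\mathbf C_0=H+m'P$. All these planes are disjoint off $L$ by (S1), so they are parallel. The claim follows.
\end{proof}

\section{A sheet touching the boundary}\label{s:touch}

Let $P=\{z=0\}$. Let $H$ be the half-plane bounded by $L$ with inner conormal $e_H=\cos\vartheta\,e_x-\sin\vartheta\,e_z$, where $0<\vartheta<\pi$. In this section $G$ refers to the two angles between $H$ and $P$.

\begin{propos}\label{p:split}
Let $V_j\in\cS(B_3)$ converge to $H+P$, with metrics converging to the Euclidean one. For large $j$ we have $V_j=V_j'+V_j''$ in $B_1$, where the supports meet only in $L$, $V_j'\to H$, $V_j''\to P$, and $V_j''$ is stationary for all vector fields.
\end{propos}

\subsection{Graphical decomposition}
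Let $\cW$ be the set of $W\in\cS(\RR^3)$ with $\Theta(W)\le3/2$. If some point of $L$ has density $3/2$, then $W$ is a book by monotonicity. Otherwise $W$ is a smooth embedded surface with boundary $L$, and we call it \emph{smooth}. To $W\in\cW$ we associate
\[
\sigma=(1-f\cdot e_H)\,\haus^1|_L,\qquad \mu(\varphi)=-\int_{\{z>0\}}\nabla z\cdot\nabla\varphi\,d\|W\|,\qquad \nu=\sigma+\mu.
\]
These are nonnegative measures, since $\mu$ is the Laplacian of the subharmonic function $z_+$. They scale like lengths and depend weakly continuously on $W$.

\begin{lemma}\label{l:zero}
If $\nu=0$, then $W=H$ or $W=H+(P+he_z)$ with $h\ge0$.
\end{lemma}

\begin{proof}
For books this follows from Proposition \ref{p:cones}. If $W$ is smooth, its conormal is $e_H$, so it contains $H$ by unique continuation. The rest has density at most $1$ at infinity. It is therefore empty or a plane, which is horizontal because $\mu=0$, and disjoint from $H$.
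\end{proof}

Fix a small $\theta>0$, and call a ball $B_s(q)$ with $q\in L$ \emph{heavy} if $\nu(B_s(q))\ge\theta s$. We use the following construction for smooth $W$ in two situations:
\begin{itemize}
\item in $\RR^3$, when $\nu$ is finite and the cone at infinity is $H+P$;
\item in a fixed ball, when $W$ is sufficiently close to $H+(P+he_z)$ in a much larger one.
\end{itemize}
In the second case we only consider heavy balls inside the larger ball; they are then very small. By Vitali's lemma there are disjoint heavy balls $B_{s_i}(y_ie_y)$ such that each heavy ball lies in some $B_{5s_i}(y_ie_y)$. Put
\[
\varrho(y)=\sup_i\,(20s_i-|y-y_i|)_+.
\]
If $r(X)\ge\varrho(y)/2$, no ball $B_s(ye_y)$ with $s\ge r(X)$ is heavy. By Lemma \ref{l:zero} and compactness, near $X$ and at scale $r(X)$ the surface is smoothly close to one of the models in that lemma. The error $\eta$ tends to $0$ with $\theta$.

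On each of the three pages of $H+P$ use coordinates $(y,t)$, $t\ge0$, and let $D=\{t>\varrho(y)\}$. Continuing the three sheets inward from large $r$ gives the following.
\begin{itemize}
\item[(G1)] $W$ consists of the graphs over $D$ of functions $u^\pm$, on the two halves of $P$, and $v$, on $H$, together with a remainder. The gradients are at most $\eta$.
\item[(G2)] The area of the remainder and $\int\varrho\,dy$ are at most $C\sum s_i^2$.
\item[(G3)] On $\partial D$ we have $|v|\le\varrho$ and $u^\pm\ge-\varrho$. Where $\varrho=0$, the boundary values of $u^+$ and $u^-$ agree.
\end{itemize}
For (G2), the part in $\{r\le2\varrho\}$ is estimated by monotonicity. The rest of the remainder is a nearly horizontal sheet, which continues the graphs of $u^\pm$ over $\{|x|\le\varrho\}$. For the last statement in (G3), a sheet which reaches $x=0$ at positive height continues across.

\subsection{Instability of a neck}
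\begin{lemma}\label{l:finite}
If $W\in\cW$ and $\nu(\RR^3)<\infty$, then $\nu=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:zero} and monotonicity we may assume that $W$ is smooth, with cone $H+P$ at infinity. Here $\sum s_i<\infty$, so $r$ is bounded on $W\cap G$. The proof of \eqref{e:barrier} applies to $W/R$ with $\kappa=C/R$. Letting $R\to\infty$ shows that $v$ and the negative parts of $u^\pm$ are bounded.

Suppose $\mu=0$. Then $W\cap\{z>0\}$ is empty or a horizontal plane. In the second case the rest of $W$ is $H$. In the first case Lemma \ref{l:liouville} gives $W=H+P$, because a horizontal plane below $L$ would cross $H$. It remains to exclude $\mu(\RR^3)=2\pi\alpha>0$.

\emph{Step 1: growth of the height.} Set $M(R)=(\pi R^2)^{-1}\int_{W\cap B_R}z_+$. As $z_+$ vanishes on $L$, the weighted monotonicity formula gives
\[
M(R)-M(1)=\frac1\pi\int_{W\cap B_R\setminus B_1}z_+\frac{(X\cdot N)^2}{|X|^4}+\frac1{2\pi}\int_1^R\frac{ds}{s^3}\int_{B_s}(s^2-|X|^2)\,d\mu.
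\]
The last term is at most $\alpha\log R$. The mean value inequality gives
\[
\sup_{W\cap B_R}z\le(1+1/k)^2M((k+1)R)\qquad\text{for }k\ge1.
\]
Since $(X\cdot N)^2/|X|^4$ is integrable, for every $\varepsilon>0$ we get $M(R)\le C_\varepsilon+\alpha\log R+\varepsilon M(2R)$. Iterate, using $M(R)\le CR$. This yields
\[
\sup_{W\cap B_R}z\le(\alpha+o(1))\log R.
\]

Write $S=\log R$, $\zeta=\log|X|$ and $W_R=W\cap\{z>0\}\cap B_R\setminus B_1$. Testing $\mu$ with $(t-z)_+$ times a logarithmic cutoff gives $\int_{\{0<z<t\}}|\nabla z|^2\le2\pi\alpha t$. Therefore, up to errors $o(S)$,
\[
\int_{W_R}|\nabla z|^2\le2\pi\alpha^2S,\qquad \int_{W_R}\nabla z\cdot\nabla\zeta=2\pi\alpha S,\qquad \int_{W_R}|\nabla\zeta|^2\le2\pi S.
\]
The middle integral is $\int_1^R\mu(B_s)\,ds/s$, and the last bound uses the cone at infinity. Consequently
\begin{equation}\label{e:log}
\int_{W_R}|\nabla z-\alpha\nabla\zeta|^2=o(S).
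\end{equation}

\emph{Step 2: the lower part.} Test the minimal surface equation on $D$ with $\varphi^2v$, and with $\varphi^2$ times the negative parts of $u^\pm$, where $\varphi$ is a cutoff at scale $R$. By (G3) the boundary terms are at most $C\int\varrho<\infty$. So these bounded functions have finite Dirichlet energy. Together with (G2), this gives
\begin{equation}\label{e:lower}
\int_{W\cap B_R\cap\{z\leq0\}}(X\cdot N)^2\le CR^2\qquad\text{for }R\geq1.
\end{equation}

\emph{Step 3: the variation.} We dilate fully below $P$ and only horizontally above $P$. Let $X_0=X-z_+e_z$, and let $\chi$ be $1-\zeta/S$ truncated to $[0,1]$. Since $W$ is smooth, \eqref{e:second} applies to the Lipschitz fields $Y=\chi X_0$ and $Z=\chi^2X_0$. For $z<0$ the integrand is $(X\cdot N)^2|\nabla\chi|^2$. For $z>0$ it is
\[
-\chi^2|\nabla z|^4+(X_0\cdot N)^2|\nabla\chi|^2-2\chi|\nabla z|^2X_0\cdot\nabla\chi+4\chi(X_0\cdot\nabla z)(\nabla z\cdot\nabla\chi).
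\]
The terms containing $|\nabla\chi|^2$ contribute $O(1/S)$, by \eqref{e:lower} and because $|X_0\cdot N|\le|X||\nabla z|$ for $z>0$. By \eqref{e:log}, the last two terms contribute
\[
-\frac{2\alpha^2}S\int_{W_R}\chi|\nabla\zeta|^2\,X_0\cdot\nabla\zeta+o(1).
\]
The bounded function $X_0\cdot\nabla\zeta$ equals $1$ on the blow-down $P$. So this expression has nonpositive upper limit. Hence $\int_{\{z>0\}}|\nabla z|^4=0$, contradicting $\alpha>0$.
\end{proof}

\subsection{Linearization}
A \emph{frame} is a pair $(H',P')$ obtained by rotating $H$ and $P$ about $L$, independently, by angles at most $\delta$. Given a frame, define $\sigma'$ using $H'$. At points within angle $2\delta$ of $H$, let $\tau'$ be the sine of the angle between the tangent plane of $W$ and $H'$. Elsewhere let it be the sine of the angle with $P'$. For $q\in L$ set
\[
E(q,s)=\min_{\text{frames}}\Big(\sigma'(B_s(q))+\frac1s\int_{W\cap B_s(q)}\tau'\Big),\qquad A(q,s)=\frac1s\int_{W\cap B_s(q)}|a|.
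\]
The next lemma says that, to first order, the sheet near $P$ has either a crease along $L$ or a slope along $L$, but not both.

\begin{lemma}\label{l:linear}
Let smooth $W_j\in\cW$ converge to $H+(P+he_z)$, with $0\le h\le1/2$. Assume that $\beta_j=E_j(0,1)>0$, and that $E_j(0,s)\le s^{1.1}\beta_j$ for dyadic $s\in[1,T_j]$, where $T_j\to\infty$. Along a subsequence, one of the following holds:
\begin{itemize}
\item[(a)] $h=0$, and $A_j(0,s)=o(\beta_j)$ for every $s$;
\item[(b)] $A_j(0,1)/\beta_j\to1$, and $\partial_yu_j^\pm/\beta_j$ converges to a nonzero constant, locally uniformly off $\{x=0\}$.
\end{itemize}
If $h=0$, then in both cases $E_j(q,s)/\beta_j\to s$, locally uniformly in $q\in L$ and $s>0$.
\end{lemma}

\begin{proof}
Note that $\beta_j\to0$. We may decrease $T_j$, as long as $T_j\to\infty$. Optimal frames at scales $s$ and $2s$ differ by angles at most $C\beta_js^{0.1}$. Work in the optimal frame at scale $1$, which converges to $(H,P)$, and rotate so that its plane is $\{z=0\}$. Since $\sigma$ has density $|f-e_H|^2/2$, we obtain
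\begin{equation}\label{e:growth}
\nu_j(B_s)+\frac1s\int_{W_j\cap B_s}\tau\le C\beta_js^{1.1}\qquad\text{for }1\le s\le T_j/4.
\end{equation}
All estimates below are local, with constants depending on the ball.

\emph{Step 1: heavy balls are small.} For fixed $\theta$, heavy balls in a bounded region have radius $o(\beta_j)$. Indeed, their radii are $O(\beta_j)$ by \eqref{e:growth}. If one had radius comparable to $\beta_j$, rescaling by $1/\beta_j$ at its center would give an element of $\cW$ with $0<\nu(\RR^3)<\infty$. This contradicts Lemma \ref{l:finite}.

Also $\sum s_i\le C\beta_j/\theta$. We can therefore let $\theta=\theta_j\to0$ so slowly that (G1)--(G3) hold with
\begin{equation}\label{e:small}
\eta_j\to0,\qquad \textstyle\sum s_i\to0,\qquad\sum s_i^2=o(\beta_j^2).
\end{equation}

\emph{Step 2: energy estimates.} The gradients of $u_j^\pm$ and $v_j$ are $O(\beta_j)$ in $L^1$. By (G3) and the Sobolev inequality, $v_j$ and the negative parts of $u_j^\pm$ are $O(\beta_j)$ in $L^2$. As in Step 2 of Lemma \ref{l:finite}, their Dirichlet energies are then $O(\beta_j^2)$. For the positive parts, harmonicity of $z$ gives, for a cutoff $\varphi$ and almost every $t>0$,
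\begin{equation}\label{e:flux}
\int_{W_j\cap\{z=t\}}\varphi|\nabla z|=-\int_{W_j\cap\{z>t\}}\nabla\varphi\cdot\nabla z\le C\beta_j.
\end{equation}

A point of the graphs at height $t>0$ is the center of a graphical disc of radius $ct$ in $\{z>0\}$. On that disc and on its subdiscs, $\int|\nabla z|^2\le C\beta_j\operatorname{osc}z$ by \eqref{e:flux}. The interior gradient estimate gives $|\nabla z|\le C(\beta_j/t)^{1/2}$ on a smaller disc. Applying it once more gives $|\nabla z|\le C(\beta_j/t)^{3/4}$ at the center. By the coarea formula,
\begin{equation}\label{e:quartic}
\int_D\big(|\nabla u_j^\pm|^4+|\nabla v_j|^4\big)\le C\eta_j^2\beta_j^2+C\beta_j\int_0^\infty\min\{\eta_j^2,(\beta_j/t)^{3/2}\}\,dt=o(\beta_j^2).
\end{equation}

\emph{Step 3: convergence.} For suitable constants $c_j^\pm$, the functions $w=(u_j^\pm-c_j^\pm)/\beta_j$ are bounded in $W^{1,1}$, hence in $L^2$. Step 2 gives $\int_{\{|w|<k\}}|\nabla w|^2\le Ck$ for $k\ge1$. As in \cite{BG}, the set $\{|\nabla w|>\Lambda\}$ therefore has area at most $Ck^{-2}+Ck\Lambda^{-2}$. Taking $k=\Lambda^{2/3}$ bounds $w$ in $W^{1,5/4}$.

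Thus these functions and $v_j/\beta_j$ converge to harmonic functions $u^\pm$ and $v$ on the half-plane. Gradients and traces converge in $L^1_{\rm loc}$. By (G3) and \eqref{e:small} we may take $c_j^+=c_j^-$, and then $u^+=u^-$ and $v=0$ on $\{t=0\}$. By \eqref{e:growth} and reflection, $v$ and $u^+-u^-$ are multiples of $t$. Put $u=(u^++u^-)/2$.

\emph{Step 4: the Hopf differential.} Use the complex coordinate $y+it$. Let $Y=Y_1+iY_2$ be smooth and compactly supported in $\{t\ge0\}$. Assume that $Y$ is real on $\{t=0\}$ and that $\bar\partial Y$ vanishes there to infinite order. Regard $Y$ as a tangent field on each page, extend it constantly in the normal direction, and use the extension from $P$ on all of $\{z\ge0\}$. An angular cutoff in $G$ joins these extensions to a Lipschitz field tangent to $L$.

On the graph of a function $w$, the first variation of this field is
\[
\int_D\Big(\dv Y+\big(\tfrac12|\nabla w|^2I-\nabla w\otimes\nabla w\big):DY+O(|\nabla w|^4)\Big).
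\]
The total first variation is zero. By \eqref{e:small} and \eqref{e:quartic}, the remainder, the first term and the last term contribute $o(\beta_j^2)$. The middle term involves only $\bar\partial Y$. Since $|\nabla w|\le C\beta_j/t^2$ for $t\ge2\varrho$, we may divide by $\beta_j^2$ and pass to the limit. The multiples of $t$ contribute nothing, and their cross terms with $u$ cancel. So $\Psi=(\partial u)^2$ satisfies
\[
\operatorname{Re}\int\Psi\,\bar\partial Y=0.
\]

Every real test function on the line is the trace of such a $Y$. Hence the holomorphic function $\Psi$ has real distributional boundary values, and it extends to an entire function. By \eqref{e:growth},
\[
|\Psi|\le C(1+|y|+|t|)^{4.2}|t|^{-4}.
\]
So $\Psi$ is a polynomial, and the bound on $y=0$ shows that it is a real constant. Therefore
\[
u=k_0+k_1t+k_2y,\qquad k_1k_2=0.
\]
If $h>0$, the sheet converges smoothly across $x=0$, so $k_1=0$.

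\emph{Step 5: conclusion.} Extend a test function $\varphi(y,t)$ from the pages in the same way, and apply (S2) to $\varphi e_H$. The graph over $H$ contributes $-\int_L\varphi+o(\beta_j)$. The other two contribute $-\sin\vartheta\sum_\pm\int\nabla\varphi\cdot\nabla u_j^\pm+o(\beta_j)$. Hence $\sigma_j/\beta_j\to2k_1\sin\vartheta\,\haus^1|_L$.

Rotating the frame by $O(\beta_j)$ changes $\sigma_j$ by $o(\beta_j)$, and adds arbitrary multiples of $t$ to $v$ and to $u^+-u^-$. If $h=0$, it follows that
\[
E_j(q,s)/\beta_j\to s\Big(4k_1\sin\vartheta+\pi\sqrt{k_1^2+k_2^2}\Big),\qquad A_j(q,s)/\beta_j\to\pi|k_2|s.
\]
The first limit is $s$, by the choice of $\beta_j$. If $k_1\ne0$ we have (a). If $k_1=0$, then for any $h$ the quantities $E_j(0,1)/\beta_j$ and $A_j(0,1)/\beta_j$ have the same limit $\pi(1-h^2)|k_2|$, and we have (b).
\end{proof}

\subsection{Proof of Proposition \ref{p:split}}
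By a diagonal argument, it suffices to show that smooth surfaces $\Sigma_j\to H+P$ eventually miss $G\cap B_1$. They then split into two parts, and the boundary must belong to the part near $H$. Suppose this fails, and let $W$ be given by Lemma \ref{l:barrier}. As $W$ meets $G$ within bounded distance of $L$, it is not a book. So it is smooth and $\Theta(W)=3/2$.

Its cone at infinity is $H+P$. Indeed, the density ratios of $\Sigma_j$ at $q_j$ are close to $3/2$ at all scales $r_j\ll s\le1$. At these scales $\Sigma_j$ is close to a book as in Proposition \ref{p:cones}, contained in $H\cup\{z\ge0\}$ by \eqref{e:barrier}. Among such books $H+P$ is isolated, so the claim follows by continuity in $s$.

Also $E(q,s)>0$ for all $q,s$. Otherwise $W$ would be a half-plane plus a plane, by unique continuation, and would miss $G$. Write $E(s)=E(0,s)$.

\emph{Step 1: a crease at large scales.} Since $E(s)/s\to0$, there are dyadic $R_j\to\infty$ with $E(s)/s\le E(R_j)/R_j$ for all dyadic $s\ge R_j$. Lemma \ref{l:linear} applies to $W/R_j$. We claim that (a) holds.

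There is $R_0$ such that
\[
2^{0.9}\le E(2s)/E(s)\le2^{1.1}\qquad\text{for dyadic }s\in[R_0,R_j]\text{ and large }j.
\]
Otherwise the largest scales $s_j$ at which this fails would tend to infinity, and Lemma \ref{l:linear} at scale $\min\{2s_j,R_j\}$ would give a contradiction. Thus $E(R_j)\to\infty$, and the sum of $E(s)$ over these scales is at most $CE(R_j)$.

For large $x$, let $U(x,y)$ be the average of the heights of the sheet over $(x,y)$ and $(-x,y)$. We know that $U\ge-1$. The slope of the plane of a frame cancels in this average, so interior estimates give $|\partial_xU(s,0)|\le CE(4s)/s$. Hence $U(R_j,0)\le CE(R_j)$. In case (b), for a suitable fixed $y$, we would get $U(R_j,yR_j)\le-E(R_j)\to-\infty$. This proves the claim.

\emph{Step 2: the crease persists.} We have $\nu(B_s)=o(s)$ as $s\to\infty$. By the weak type maximal inequality there are points $o_j\in L\cap B_{R_j}$ and $\theta_j\to0$ with
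\begin{equation}\label{e:maximal}
\nu(B_s(o_j))\le\theta_js\qquad\text{for all }s>0.
\end{equation}
Call a dyadic scale $s$ \emph{good} if
\[
E(o_j,2s)\le2^{1.1}E(o_j,s),\qquad A(o_j,s)\le\tfrac12E(o_j,s),\qquad \|W\|(B_s(o_j))\ge1.4\,\pi s^2.
\]
By Step 1, all dyadic scales in $[R_j,T_jR_j]$ are good, for some $T_j\to\infty$. Very small scales are not good, because $W$ has density $1/2$ at $o_j$. Let $s_j<R_j$ be the largest dyadic scale which is not good.

Rescale $W$ at $o_j$ by $1/(2s_j)$. By \eqref{e:maximal}, Lemma \ref{l:zero} and the third condition, the limit is $H+(P+he_z)$ with $h\le1/2$. The first condition allows us to apply Lemma \ref{l:linear}, and the second excludes (b). So (a) holds. But then $s_j$ is good for large $j$, a contradiction.\qed

\section{Stability and compactness}\label{s:compact}

Let $V$ be as in Theorem \ref{t:reg}, in Fermi coordinates with $q=0$. Off $L$ it is smooth and embedded, with curvature at most $C/r$.

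\subsection{A boundary point lemma}
There is a fixed small $\theta$ such that, in any ball $B_{\theta r(Z)}(Z)$ near $0$, the sheets of $\spt V$ which pass close to $Z$ are disjoint graphs with small gradient. We call $(X,Y)$ a \emph{pair} if $X$ and $Y$ lie on different such sheets around their midpoint $Z$, and $|X-Y|\le\theta^2r(Z)$. Distances here are Euclidean. The next proof uses a two-point maximum principle, a method surveyed in \cite{Br}.

\begin{lemma}\label{l:hopf}
There is $c>0$ such that $|X-Y|\ge c\,r(Z)$ for every pair whose midpoint $Z$ is close to $0$ and lies in the cone $\{|y|\le r\}$.
\end{lemma}

\begin{proof}
Let $\psi=r+\Lambda(2r^2-y^2)$, with $\Lambda$ large, and let $\rho=1/(10\Lambda)$. It suffices to show, for small $c$, that $|X-Y|-c\psi(Z)\ge0$ for all pairs with $Z\in\overline B_\rho$. The function has nonnegative lower limit as $r\to0$. On $\partial B_\rho$, the set $\{\psi>0\}$ stays away from $L$, so distinct sheets there are uniformly separated. Thus, if the inequality fails for small $c$, there is a negative interior minimum. At that minimum, with $w=|X-Y|$,
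\[
0<w\le2cr,\qquad\Lambda y^2\le2r.
\]

The difference of the two graphs is a positive solution of a linear elliptic equation. By the Harnack and Schauder estimates, the tangent planes at $X$ and $Y$ differ by at most $Cw/r$. The metric is Euclidean up to $O(r)$ and the curvature is $O(1/r)$. So the same estimates show that the Euclidean mean curvature vectors $\mathbf H_X,\mathbf H_Y$ are bounded and differ by at most $Cw/r$. The constants do not depend on $\Lambda$ or $c$.

Put $n=(X-Y)/w$ and write $D\psi(Z)=\psi_nn+\psi_1e_1$, where $e_1,e_2,n$ is orthonormal. By the first order conditions, the normals at $X$ and $Y$ are parallel to $n\mp\frac c2D\psi$. So both tangent planes contain $e_2$, and they contain respectively
\[
e_X=\cos\alpha_X\,e_1+\sin\alpha_X\,n,\qquad e_Y=\cos\alpha_Y\,e_1-\sin\alpha_Y\,n,
\]
where
\[
\tan\alpha_X=\frac{c\psi_1}{2-c\psi_n},\qquad \tan\alpha_Y=\frac{c\psi_1}{2+c\psi_n}.
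\]
It follows that $|\alpha_X|,|\alpha_Y|\le Cw/r$ and $|\alpha_X-\alpha_Y|\le Cc|\psi_n|w/r$.

Move $(X,Y)$ along geodesics of the induced Euclidean metric in the directions $(e_X,e_Y)$ and $(e_2,e_2)$, and add the second derivatives. For $|X-Y|$ the result is
\[
\frac{(\cos\alpha_X-\cos\alpha_Y)^2}w+n\cdot(\mathbf H_X-\mathbf H_Y)\le Cc^5\frac{\psi_n^2}r+Cc.
\]
The midpoint moves with velocities $e_2$ and $(1+O(c^2))e_1+O(c^2\psi_n)n$. On the plane $n^\perp$, the Hessian of $r$ has trace at least $(n\cdot\partial_r)^2/r$, and that of $2r^2-y^2$ has trace at least $2$. So for $\psi(Z)$ the result is at least
\[
\frac{(n\cdot\partial_r)^2}{2r}+\Lambda-Cc^4\frac{\psi_n^2}r-C.
\]
Finally,
\[
\psi_n^2\le C(n\cdot\partial_r)^2+C\Lambda^2y^2\le C(n\cdot\partial_r)^2+C\Lambda r.
\]
Choose first $\Lambda$ large and then $c$ small. The second derivatives of $|X-Y|-c\psi(Z)$ then have negative sum, a contradiction.
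\end{proof}

\subsection{Proof of Theorem \ref{t:reg}}
By the argument for (S4), each tangent cone of $V$ at $0$ is a book. It belongs to $\cS$ away from $0$, so it is $H+mP$ by Proposition \ref{p:cones}. By Lemma \ref{l:hopf}, each geometrically distinct page is the limit of a single sheet of $\spt V$, which has the same multiplicity as the page.

Let $V_k$ be the part of $\spt V\setminus L$ where $V$ has multiplicity $k$, counted once. It is stationary off $L$, so Allard's theory \cite{Al} applies to it. Parts of $V$ with density zero at the origin vanish near it. There are four cases.

\emph{Case 1: some tangent cone has $m=0$.} The conclusion is (S3).

\emph{Case 2: some tangent cone has $m\ge1$ and $H\subset P$.} Near $0$ we have $V=(m+1)V_{m+1}+mV_m$. Both parts have density $1/2$, so they are smooth surfaces with boundary $L$. By Proposition \ref{p:cones} their conormals are opposite at all nearby points. Their union is therefore a smooth minimal surface $S$, and $V=V_{m+1}+m|S|$.

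\emph{Case 3: some tangent cone has $m\ge2$ and $H\not\subset P$.} Now $V=V_1+mV_m$ near $0$, and $V_1$ is smooth with boundary $L$. At nearby points of $L$ the cones of $V_m$ have at most two pages, by upper semicontinuity. The number is even, since circles around $L$ meet $V_m$ an even number of times. Proposition \ref{p:cones}, applied to $V$, shows that two such pages are opposite. The first variation of $V_m$ has bounded density on $L$, and this density is therefore zero almost everywhere. So $V_m$ is stationary, with density $1$ at $0$, and it is smooth by Allard's interior theorem.

\emph{Case 4: all tangent cones have $m=1$ and $H\not\subset P$.} These cones form a compact set. Hence Proposition \ref{p:split} applies at every point $q'\in L\setminus\{0\}$ near $0$, at scale $|q'|/4$. Away from these balls, $V$ has three separate sheets. So in a punctured ball $V=V'+V''$, where $V''$ is stationary and the densities at $0$ are $1/2$ and $1$. Stationarity extends across $0$ by a cutoff argument. Both parts are smooth by Allard's theorems.

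The last assertion of the theorem follows from the form of the cone and the embeddedness of $V$ off $L$.\qed

\section{Replacements at the boundary}\label{s:repl}

Let $V$ be given by Proposition \ref{p:am}. It is smooth off $\gamma$ by Proposition \ref{p:interior}.

\begin{propos}\label{p:repl}
Let $\An'\subset\subset\An$ be small annuli centered at a point of $\gamma$, with $V$ almost minimizing in $\An$. Then in $\An'$ the varifold $V$ is a limit of smooth, properly embedded, stable minimal surfaces with boundary $\gamma$.
\end{propos}

\begin{proof}
Take $T_j,\varepsilon_j,\delta_j$ as in the definition. Consider the endpoints of paths from $T_j$ which are constant outside $\overline{\An'}$ and on which the supremum of the mass is less than $\mass(T_j)+\delta_j$. Let $T_j^*$ be a flat limit of a mass minimizing sequence of such endpoints. By Lemma \ref{l:paste} it is itself an endpoint, so it attains the minimum. In particular it is stationary and stable in $\An'$.

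The chain $T_j^*$ minimizes mass in all sufficiently small balls $B_s\subset\An'$ around any given point. Indeed, suppose $T_j^*+\partial D$, with $D\subset B_s$, had smaller mass. In local coordinates, the path $T_j^*+\partial(D\cap\{x<t\})$ has mass at most $\mass(T_j^*)+\|T_j^*\|(\overline B_s)+Cs^2$. For small $s$ it is admissible, a contradiction.

So $T_j^*$ is smooth off $\gamma$, by the regularity of minimizers modulo $2$. Its tangent cones on $\gamma$ are minimizing books with an odd number of pages. Among three or more pages, two form an angle less than $\pi$, and cutting that corner saves area. So there is one page. By (S3), $T_j^*$ is a smooth embedded surface with boundary $\gamma$ in $\An'$.

Let $V^*=\lim|T_j^*|$. Concatenating paths shows that $V^*$ is almost minimizing in $\An$. Hence it is smooth in $\An\setminus\gamma$. It agrees with $V$ outside $\overline{\An'}$, and neither varifold charges $\gamma$.

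Neither support has a component in $\An\setminus\gamma$ which is contained in $\overline{\An'}$. Such a component has finite area, so it would be stationary for the field $\mathbf x$ of Fermi coordinates, which vanishes on $\gamma$. But that field has tangential divergence $1+a^2+O(r)>0$. Unique continuation now gives $V^*=V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:minmax}]
By Propositions \ref{p:tight}, \ref{p:am} and \ref{p:repl}, Theorem \ref{t:reg} applies at every point of $\gamma$. The condition that the local sheet $S$ is present and contains the local $\Sigma$ is open and closed along $\gamma$.

If it never holds, the local pieces form an immersed compact surface with locally constant multiplicity. The component with boundary has multiplicity one and is a solution. The other components are closed, embedded and pairwise disjoint.

If it always holds, $\spt V$ is a closed embedded surface, and the multiplicity jumps by one across $\gamma$. Let $\Sigma$ be the closure of the component of $\spt V\setminus\gamma$ on the side of higher multiplicity. Then $V-|\Sigma|$ is a closed embedded minimal surface with multiplicities.

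The statement on stability follows from Proposition \ref{p:am}.
\end{proof}

\section{Proofs of Theorem \ref{t:main} and Corollary \ref{c:main}}\label{s:final}

By the implicit function theorem, the metrics with at least a given number of nondegenerate embedded solutions form an open set. We must show that this set is dense. If it is not, the number of such solutions is bounded on some open set of metrics. Near a metric where this number attains its maximum $k$, we find an open set $\cU$ on which they are exactly $\Sigma_1(g),\dots,\Sigma_k(g)$, depending smoothly on $g$. Let $a_i(g)$ be their areas and $f_i(g)$ their inner conormals.

\medskip\noindent\textbf{Step 1: there are no other solutions.}
Let $\Sigma$ be any solution for $g\in\cU$. Remove from it a collar of width $t$. The remaining surface is embedded. It is nondegenerate for all small $t>0$, because the Dirichlet eigenvalues of the Jacobi operator increase strictly with $t$. Its boundary is $\phi_t(\gamma)$, for diffeomorphisms $\phi_t$ tending to the identity. So its preimage under $\phi_t$ is one of the $\Sigma_i(\phi_t^*g)$. Letting $t\to0$ gives $\Sigma=\Sigma_i(g)$.

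\medskip\noindent\textbf{Step 2: moving $\gamma$ without changing the areas.}
Shrink $\cU$ around a metric where the span of the $f_i$ has maximal dimension $d$. After reordering, $f_1,\dots,f_d$ is a basis of this span throughout $\cU$.

For a vector field $Y$, let $\phi_Y$ be its time-one flow. The differential of $Y\mapsto a_i(\phi_Y^*g)$ at $0$ is $-\int_\gamma f_i\cdot Y$. Therefore, along any smooth path of pullbacks in $\cU$ on which $a_1,\dots,a_d$ are constant, all the $a_i$ are constant.

Fix $g_0\in\cU$. Every $1$-jet at a point $q\in\gamma$ is attained by a field in the common kernel of these $d$ differentials, since we can correct by fields vanishing near $q$. By compactness of $\gamma$, there is a finite-dimensional space of fields on which the differentials are independent, and whose common kernel attains all $1$-jets at every point of $\gamma$.

For $g$ near $g_0$, the implicit function theorem gives a small connected submanifold $\mathcal Y_g$ of this space, containing $0$, on which
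\[
a_i(\phi_Y^*g)=a_i(g)\qquad\text{for all }i.
\]
The tangent lines of the curves $\phi_Y(\gamma)$, $Y\in\mathcal Y_g$, fill a neighborhood of the tangent lines of $\gamma$. This neighborhood can be chosen independent of $g$. After shrinking $\cU$, we obtain an open set $O\supset\gamma$ with the following property: for every $g\in\cU$, every surface meeting $O$ is crossed transversally by one of these curves.

\medskip\noindent\textbf{Step 3: the closed part avoids $O$.}
We claim that for every $g\in\cU$ and every $p$,
\begin{equation}\label{e:avoid}
\omega_p(g,\gamma)=a_i(g)+\|S\|(\M)
\end{equation}
for some $i$ and some closed embedded minimal surface $S$, with multiplicities and possibly empty, which does not meet $O$.

For a generic metric, the connected closed embedded minimal surfaces are nondegenerate, hence countable, and their areas are linearly independent over $\mathbb Q$; see \cite{W1} and \cite[Section 3]{MMN}. Let $\Gamma$ be the countable group generated by these areas. The $f_i$ are distinct, by unique continuation. Pulling back by a small diffeomorphism, which does not change $\Gamma$, we can therefore arrange that $a_i-a_j\notin\Gamma$ for $i\ne j$.

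So for a dense set of $g\in\cU$, the value $a_i(g)+\|S\|(\M)$ determines both $i$ and $S$. Take such a $g$. By Theorem \ref{t:minmax} and Steps 1 and 2, the continuous function $Y\mapsto\omega_p(\phi_Y^*g,\gamma)$ takes only countably many values on $\mathcal Y_g$. It is therefore constant. Consequently the closed part given by Theorem \ref{t:minmax} for $\phi_Y^*g$ is $\phi_Y^{-1}(S)$, with the same $S$ for all $Y$. This $S$ is tangent to each $\phi_Y(\gamma)$ wherever it meets it, so it misses $O$. It is also stable in one annulus of every $\ell$-tuple.

For general $g\in\cU$, take such metrics $g_j\to g$, with closed parts $S^j$. Their masses are bounded. By Schoen's estimate, a subsequence converges smoothly, with multiplicity, away from a finite set. Indeed, infinitely many points of curvature blow-up would give an $\ell$-tuple with one such point in each annulus. The limit is stable in one annulus of every $\ell$-tuple, hence in a punctured ball around each point. Its isolated singularities are therefore removable \cite{GL,MPR}. This proves \eqref{e:avoid}.

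\medskip\noindent\textbf{Step 4: the Weyl law.}
Take $g\in\cU$ with only countably many closed embedded minimal surfaces. Choose a nonzero smooth $\varphi\ge0$ supported in $O$, so small that $g_t=(1+t\varphi)g\in\cU$ for $0\le t\le1$. The surfaces $S$ in \eqref{e:avoid} for $g_t$ are $g$-minimal, and their areas do not depend on $t$.

So $[0,1]$ is a countable union of closed sets, on each of which the Lipschitz function $t\mapsto\omega_p(g_t,\gamma)$ differs from some $a_i(g_t)$ by a constant. Its derivative is thus bounded almost everywhere, independently of $p$. Hence $\omega_p(g_1,\gamma)-\omega_p(g,\gamma)$ is bounded in $p$. Since $\Vol(\M,g_1)>\Vol(\M,g)$, this contradicts \eqref{e:weyl}, and Theorem \ref{t:main} follows.\qed

\begin{proof}[Proof of Corollary \ref{c:main}]
For each $k$, the pairs $(g,\gamma)$ with at least $k$ nondegenerate embedded solutions form an open set. It is dense among the null-homologous pairs by Theorem \ref{t:main}. The Kuratowski--Ulam theorem gives the conclusion.
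\end{proof}

\end{document}
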